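\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tP}{\widetilde{\Psi}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\kb}[2]{| #1 \rangle\langle #2 |}
\newcommand{\step}[1]{\vspace{1ex}\noindent{\itshape #1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
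\numberwithin{equation}{section}

\begin{document}
\title{Point-Interacting Bosons in the Plane:\\ Focusing Dynamics up to the Blow-Up Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dynamics of $N$ bosons in the plane with two-body point interactions of
scattering length $\ee^{4\pi N/b}$. A condensate of such particles is expected to follow the
focusing cubic Schr\"odinger equation with coupling $b$. We prove this for every $b>0$ and up
to the blow-up time, although for large $b$ the ground state energy is negative and
exponentially large in $N$. For factorized initial data we obtain two results. First, the
expected number of particles outside the condensate is $O(\log N)$. Second, the wave function
converges in norm, up to a phase, to its Bogoliubov approximation. Both results also hold for
attractive potentials of any range between $0$ and $1/N$. The proof applies the counting method
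of Knowles and Pickl to an auxiliary dynamics in which large clusters are forbidden.
\end{abstract}

\section{Introduction}

Let $N$ bosons move in the plane and interact only when two of them meet. Their state space
$\mathcal H^{(N)}$ is the symmetric subspace of $L^2(\R^{2N})$, and their Hamiltonian is
defined by a limit. Fix a smooth radial function $v\geq0$, supported in the unit disc, with
$\int v=1$. For $\eps>0$ and small $g>0$ set
\begin{equation}\label{H}
H_N^\eps=\sum_{i=1}^N(-\Delta_i)-\sum_{i<j}V(x_i-x_j),\qquad V(x)=g\,\eps^{-2}v(x/\eps).
\end{equation}
The regular radial solution of $2\Delta f+Vf=0$ may be normalized so that
$f(x)=\log(\fa/|x|)$ for $|x|\geq\eps$. This defines the scattering length $\fa$. Rescaling
$x$ by $\eps$ and expanding in $g$ shows that $f>0$ for $|x|\leq\eps$ and
\begin{equation}\label{ag}
\log(\fa/\eps)=4\pi/g+c_v+O(g).
\end{equation}
We regard $\fa$ and $\eps$ as the parameters, and $g$ as determined by \eqref{ag}. It is a
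theorem of Griesemer and Hofacker \cite{GH} (see also \cite{GQT}) that, for fixed $N$ and
$\fa$,
\begin{equation}\label{limit}
H_N^\eps\longrightarrow H_N^0\quad\text{in the norm resolvent sense as }\eps\to0 .
\end{equation}
Here $H_N^0$ is the self-adjoint point interaction Hamiltonian of Dell'Antonio, Figari and
Teta \cite{DFT}, also called the TMS Hamiltonian or the two-dimensional delta-Bose gas.

We are interested in $\Psi_N(t)=\ee^{-\ii tH_N^\eps}\Psi_N(0)$, above all for $\eps=0$. The
basic initial state is $\Psi_N(0)=\varphi_0^{\otimes N}$. At distances of order one the
attraction has effective strength $4\pi/\log\fa$. Kinetic and potential energy are therefore
comparable if $\log\fa\approx4\pi N/b$ with $b>0$ fixed. One then expects almost all particles
to occupy the solution of
\begin{equation}\label{NLS}
\ii\partial_t\varphi=-\Delta\varphi-b|\varphi|^2\varphi,\qquad\varphi(0)=\varphi_0,\qquad
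\norm{\varphi_0}_2=1.
\end{equation}
In terms of the reduced density matrices $\gamma_N^{(k)}$ of $\Psi_N$, normalized to trace
one, this means that
\[
\alpha_N(t):=1-\av{\varphi(t),\gamma_N^{(1)}(t)\varphi(t)}
\]
tends to zero.

The problem has a threshold $b_*=\norm Q_2^2\approx11.7$, where $Q$ is the positive radial
solution of $-\Delta Q+Q=Q^3$ in $H^1$. For $b\geq b_*$ solutions of \eqref{NLS} may blow up.
For the particle system, Frank and Seiringer \cite{FS} recently determined the exponential
growth rate of the binding energy, which had been predicted in \cite{HS}; see also \cite{LW}.
In the present units the ground state energy of $H_N^0$ is
$-\exp(8\pi N(b_*^{-1}-b^{-1})+o(N))$. For $b>b_*$ a condensate thus lies exponentially far
above the bottom of the spectrum, and conservation of energy gives no useful bound.

In one dimension, where the delta potential is a form-bounded perturbation, the cubic equation
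was derived from point interactions by Ammari and Breteaux \cite{AB}. In two dimensions the
derivations known to us all concern potentials of positive range. Jeblick, Leopold and Pickl
\cite{JLP} treated repulsive potentials of exponentially small range. For attractive
potentials of range $N^{-\beta}$ the first result is due to Chen and Holmer \cite{CH}. It was
extended by Jeblick and Pickl \cite{JP}, and Nam and Napi\'orkowski \cite{NN} obtained a norm
approximation for $\beta<1$. These works, and the recent one of Reichmann \cite{Re}, assume
that the attraction is weak enough for the gas to be stable; see \cite{JV} for stability at
very short range. Bo{\ss}mann, Dietze and Nam \cite{BDN} removed this assumption and reached
the blow-up time, for ranges $N^{-\beta}$ with $\beta<3/2$.

In this article we derive \eqref{NLS} from $H_N^0$ itself, for every $b>0$ and on every compact
interval before the blow-up time. The bound on $\alpha_N$ is optimal up to a factor $\log N$,
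and we also prove a norm approximation. To our knowledge, convergence was not known for point
interactions for any $b>0$. The estimates are uniform in $0\leq\eps\leq1/N$. For potentials of
the form \eqref{H} they therefore also remove the restriction $\beta<3/2$.

The method is that of Knowles and Pickl \cite{KP}, which builds on \cite{P1}. One counts the
particles outside the condensate, writes the singular potential as the divergence of a square
integrable vector field, and controls the resulting gradients by conservation of energy. In the
plane \cite{KP} allows singularities in $L^p$ with $p>1$, so a delta function lies at the
excluded endpoint. To reach it we write $V$ as $-2\nabla\cdot\xi-2|\xi|^2$ plus a milder
potential, with $\xi$ bounded in $L^2$ uniformly in $\eps$. To deal with the instability we
impose a Dirichlet condition that forbids macroscopic clusters. Comparison with a truncated
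dynamics is also used in \cite{LNS,NN,BDN}, where the number of excited particles is truncated.
The error of such a truncation contains the interaction, which for $\eps=0$ is not an operator
on $L^2$. A truncation in configuration space commutes with the interaction, and its error
turns out to be small in $L^2$.

The article is organized as follows. Section \ref{sec:clusters} contains a priori estimates for
wave functions without large clusters. In Section \ref{sec:main} we state and prove the bound
on $\alpha_N$; see Theorem \ref{thm:main}. Section \ref{sec:norm} is devoted to the norm
approximation; see Theorem \ref{thm:norm}. The last two sections each begin with an outline of
the argument.

\subsubsection*{Notations}
Indices on operators and functions label particles. Thus $x_{12}=x_1-x_2$ and
$V_{12}=V(x_{12})$. We write $\norm\cdot$ for $L^2$ norms and operator norms, and
$\av A=\av{\Psi,A\Psi}$. Sobolev norms are $\norm{(1-\Delta)^{m/2}\,\cdot\,}$ in every
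dimension.

We distinguish two kinds of generic constants. The letter $\kappa$ denotes a constant
depending only on $b$ and $v$. The letter $C$, and constants in $O(\cdot)$, may also depend on
the solution $\varphi$, the time interval, the constant in (A2) below, and the parameters
$\sigma,r$ of Section \ref{sec:clusters}. Neither depends on $N$, $\eps$ or $\Psi_N(0)$. In
proofs $N$ is large. We abbreviate
\[
\delta=\frac{\log N}{N},\qquad\lambda=N^{-3},\qquad\ell=N^{-16},\qquad\ell_*=N^{-34},
\]
and let $P=\ee^{\lambda^2\Delta}$ act on all variables. Finally,
$\theta:[0,\infty)\to[0,1]$ is a fixed smooth nonincreasing function, equal to $1$ on $[0,1/2]$
and to $0$ on $[1,\infty)$.

\section{Wave functions without large clusters}\label{sec:clusters}

Throughout this section $0<\eps\leq1/N$ and $\log\fa=4\pi N/b+O(\log N)$. In particular
$g\leq\kappa/N$.

For $\ell_*\leq s\leq1$ put $\theta_s=\theta(|x|/s)$ and
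\[
\xi^s=\theta_s\nabla\log f\quad\text{if }s\geq2\eps,\qquad\xi^s=0\quad\text{if }s<2\eps .
\]
Let $f_s$ satisfy $\nabla\log f_s=\xi^s$ and $f_s=1$ for $|x|\geq s$. Define $U^s$ by
\begin{equation}\label{div}
V=-2\nabla\cdot\xi^s-2|\xi^s|^2+U^s,\qquad\text{that is,}\qquad-2\Delta f_s=(V-U^s)f_s .
\end{equation}
If $s<2\eps$ then $U^s=V$. Otherwise
$U^s=2\nabla\theta_s\cdot\nabla\log f+2(\theta_s^2-\theta_s)|\nabla\log f|^2$, which is
supported in $s/2\leq|x|\leq s$.

For $|x|\geq\eps$ the function $f$ is explicit. For $|x|\leq\eps$ rescaling gives
$|\nabla^j\log f|\leq\kappa g\eps^{-j}$ for $j=1,2$. Since $V\geq0$, the flux
$-x\cdot\nabla f$ increases from $0$ to $1$, and $1\leq f_s\leq f/f(s)$ for $|x|\leq s$. With
$\bar s=\max(s,2\eps)$ these facts yield
\begin{gather}
|\xi^s|\leq\frac{\kappa}{N(|x|+\eps)},\qquad|\nabla\xi^s|\leq\frac{\kappa}{N|x|^2},\qquad
\norm{\xi^s}\leq\kappa,\label{xi}\\
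|\nabla f_s|\leq\frac{\kappa}{N|x|},\qquad1\leq f_s\leq1+\frac\kappa N\log_+\frac{s}{|x|},
\label{fs}\\
|U^s|\leq\frac{\kappa}{N\bar s^2}\one_{|x|\leq\bar s},\qquad(N-1)\int U^s=b+O(\delta),\qquad
|U^s|(f_s-1)\leq\frac\kappa N|U^s|.\label{U}
\end{gather}

Introduce the Jastrow factor $F_s$ and the associated gradient,
\[
F_s=\prod_{i<j}f_s(x_{ij}),\qquad D_i^s=F_s\nabla_iF_s^{-1}=\nabla_i-\sum_{j\neq i}\xi^s_{ij}.
\]
Expanding the square and using \eqref{div}, we find for symmetric $\Psi\in H^1$ that the energy
per particle is
\begin{equation}\label{square}
E^\Psi:=\frac1N\av{H_N^\eps}=\norm{D_1^s\Psi}^2-\frac{N-1}{2}\av{U^s_{12}}
-(N-1)(N-2)\av{\xi^s_{12}\cdot\xi^s_{13}}.
\end{equation}
We estimate the last term by means of
\[
\varrho=\Big(\sum_{i=1}^3|x_i-\bar x|^2\Big)^{1/2},\qquad\bar x=\frac{x_1+x_2+x_3}{3}.
\]

\begin{lemma}\label{lem:cyc}
Let $\zeta,\zeta'$ be odd vector fields bounded by $|x|^{-1}$, with gradients bounded by
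$|x|^{-2}$. For symmetric $\Psi$ we have
$|\av{\zeta_{12}\cdot\zeta'_{13}}|\leq\kappa\av{\varrho^{-2}}$. If both fields vanish for
$|x|>s$, we may replace $\varrho^{-2}$ by $\varrho^{-2}\one_{\varrho\leq2s}$.
\end{lemma}

\begin{proof}
Sum $\zeta_{12}\cdot\zeta'_{13}$ over the permutations of $1,2,3$. Suppose that $x_{12}$ is the
shortest side of the triangle, so that the other two sides are comparable to $\varrho$. The
terms without $x_{12}$ are at most $\kappa\varrho^{-2}$. The others add up to
$\zeta_{12}\cdot(\zeta'_{13}-\zeta'_{23})+\zeta'_{12}\cdot(\zeta_{13}-\zeta_{23})$, and each
difference is at most $\kappa|x_{12}|\varrho^{-2}$. Finally, $\varrho\leq2s$ if two sides are
at most $s$.
\end{proof}

Let $\sigma>0$ be small, depending only on $b$ and $v$, and let $r\in(0,1]$ be independent of
$N$. Define
\[
S=\frac1{N^2}\sum_{i,j=1}^N\ee^{-|x_{ij}|^2/r^2},\qquad\Omega=\{S<5\sigma^2\}\subset\R^{2N}.
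\]
On $\Omega$, a disc of radius $2r$ contains at most $\kappa\sigma N$ particles. We call a
function \emph{sparse} if it vanishes unless $x_2,\dots,x_N$ have this property. Elements of
$H_0^1(\Omega)$, extended by zero, are sparse. Sparseness is preserved by differentiation and
by operators acting on $x_1$. If $\Theta$ is sparse and symmetric in $x_3,\dots,x_N$, averaging
over these variables gives
\begin{equation}\label{sparse}
\norm{\one_{\varrho\leq r}\Theta}^2\leq\norm{\one_{|x_{13}|\leq2r}\Theta}^2
\leq\kappa\sigma\norm\Theta^2 .
\end{equation}

The next lemma is a three-particle Hardy inequality for $D^s_1$. For ordinary gradients such
inequalities may be found in \cite{HLT}. The additional terms are handled by the symmetrization
familiar from point vortex dynamics \cite{Sc}.

\begin{lemma}\label{lem:hardy}
Let $\Psi\in H^1_0(\Omega)$ be symmetric and normalized, let $s,\tau\in[\ell_*,r]$, and put
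$\omega=\tau/(\tau+\varrho)$. Then
\begin{equation}\label{hardy1}
\av{\omega\varrho^{-2}}\leq\kappa\norm{\omega^{1/2}\one_{\varrho\leq r}D_1^s\Psi}^2
+C\tau\norm{D_1^s\Psi}.
\end{equation}
In particular,
\begin{equation}\label{hardy2}
\av{\varrho^{-2}}\leq\kappa\sigma\norm{D_1^s\Psi}^2+C .
\end{equation}
\end{lemma}

\begin{proof}
Put $m=\omega\varrho^{-2}$ and $\eta_i=m\,(x_i-\bar x)$ for $i=1,2,3$. The relative coordinates
of three particles form a copy of $\R^4$ with radius $\varrho$. Hence $\av m<\infty$ by the
usual Hardy inequality, and $\sum_i\nabla_i\cdot\eta_i=(2\omega+\varrho\omega')\varrho^{-2}\geq m$.
By symmetry and integration by parts,
\begin{equation}\label{hardy3}
\tfrac13\av m\leq-2\re\av{\eta_1\Psi,D_1^s\Psi}-2\sum_{l\geq2}\av{\eta_1\cdot\xi^s_{1l}}.
\end{equation}
Exchanging particles $1$ and $2$ gives
$2|\av{\eta_1\cdot\xi^s_{12}}|=|\av{m\,x_{12}\cdot\xi^s_{12}}|\leq\kappa\av m/N$. The same
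holds for $l=3$.

For $l\geq4$, regard $\eta_1$, $m$, $\varrho$ as functions of their first argument. We claim
that
\[
|\eta_1(x)-\eta_1(y)|\leq\kappa|x-y|\,(m(x)+m(y)).
\]
Note that $\varrho$ is $1$-Lipschitz. If $|x-y|\leq\varrho(x)/2$, the claim follows from
$|\nabla\eta_1|\leq\kappa m$. Otherwise $\varrho(x),\varrho(y)\leq3|x-y|$, and it follows from
$|\eta_1|\leq\varrho m$. Exchanging particles $1$ and $l$, we obtain
\[
2|\av{\eta_1\cdot\xi^s_{1l}}|=|\av{(\eta_1(x_1)-\eta_1(x_l))\cdot\xi^s_{1l}}|
\leq\frac\kappa N\av{\one_{|x_{1l}|\leq r}\,m}.
\]
The sum in \eqref{hardy3} is thus at most $\kappa(\sigma+1/N)\av m$ in absolute value, and can
be absorbed on the left.

In the remaining term we use $|\eta_1|\leq m^{1/2}\omega^{1/2}$ for $\varrho\leq r$, and
$|\eta_1|\leq\tau/r^2$ for $\varrho>r$. Cauchy--Schwarz gives \eqref{hardy1}. For
\eqref{hardy2} take $\tau=r$ and use \eqref{sparse}.
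\end{proof}

\begin{lemma}\label{lem:apriori}
Let $\Psi\in H^1_0(\Omega)$ be symmetric and normalized. Assume that $E^\Psi\leq C$, or that
$\norm{D_1^s\Psi}\leq C$ for one $s\in[\ell_*,r]$. Then both bounds hold, the second one for
all such $s$. Moreover,
\begin{align}
\norm{\one_{|x_{12}|\leq\tau}\Psi}&\leq C\tau&&(\tau\geq\ell_*),\label{pair}\\
\norm{(D_1^s-D_1^{s'})\Psi}^2&\leq\kappa\av{\varrho^{-2}\one_{\varrho\leq2s}}+C\delta
&&(\ell_*\leq s'\leq s\leq r),\label{ranges}\\
g\,\av{V_{12}}&\leq C.\label{charge}
\end{align}
\end{lemma}

We call such a wave function \emph{controlled}.

\begin{proof}
By \eqref{square} with $s=r$, Lemma \ref{lem:cyc} and \eqref{hardy2},
\begin{equation}\label{stable}
\big|E^\Psi-\norm{D_1^r\Psi}^2\big|\leq\tfrac12\norm{D_1^r\Psi}^2+C .
\end{equation}
So in either case $\norm{D_1^s\Psi}\leq C$ for some $s$, and $\av{\varrho^{-2}}\leq C$.

Let $\Lambda=\sup_{\tau\geq\ell_*}\tau^{-2}\norm{\one_{|x_{12}|\leq\tau}\Psi}^2$, which is
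finite. A dyadic decomposition gives
\begin{equation}\label{dyadic}
\av{(\ell_*^2+|x_{12}|^2)^{-1}}\leq1+C\Lambda\log N .
\end{equation}
We use the vector field
\begin{equation}\label{zeta}
\zeta(x)=\frac{x}{\tau^2+|x|^2},\qquad\nabla\cdot\zeta\geq\frac{\one_{|x|\leq\tau}}{2\tau^2},
\qquad\bar\zeta=\frac1{N-1}\sum_{j\geq2}\zeta_{1j}.
\end{equation}
Integration by parts yields
\[
\av{(\nabla\cdot\zeta)_{12}}\leq\norm{D_1^s\Psi}^2+\norm{\bar\zeta\Psi}^2
-2\sum_{l\geq2}\av{\bar\zeta\cdot\xi^s_{1l}}.
\]
The terms with three distinct particles add up to at most $C$, by Lemma \ref{lem:cyc}. Those
with two particles add up to at most $C/N$ times \eqref{dyadic}. Hence
$\Lambda\leq C+C\delta\Lambda$, which proves \eqref{pair}.

Next, $|\xi^s-\xi^{s'}|\leq\kappa N^{-1}(|x|+\ell_*)^{-1}$. Expanding the square and using
Lemma \ref{lem:cyc} and \eqref{dyadic} gives \eqref{ranges}. Together with \eqref{stable} this
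proves the first assertion.

Finally, define $g'$ by $1/g'=1/g-1$. By \eqref{ag} this changes $\log\fa$ by $O(1)$, so
\eqref{stable} also holds for the coupling $g'$. Since $g'/g-1\geq g$, we get
$E^\Psi-\frac{N-1}2g\av{V_{12}}\geq-C$, and \eqref{charge} follows.
\end{proof}

\section{Convergence up to the blow-up time}\label{sec:main}

\subsection{Outline and main result}
As in \cite{KP} we use the projectors
\[
p(t)=\kb{\varphi(t)}{\varphi(t)},\qquad q(t)=1-p(t),
\]
so that $\alpha_N=\norm{q_1\Psi_N}^2$. For $\Theta\in\mathcal H^{(N)}\cap H^1$ we set
\[
\beta(\Theta)=\norm{q_1\Theta}^2+\norm{\nabla_1q_1\Theta}^2 .
\]

We first study a solution $\Psi(t)$ of the Schr\"odinger equation on $\Omega$ with Dirichlet
boundary conditions. It is controlled at all times. We measure its distance from the condensate
by
\begin{equation}\label{defE}
\cE=\norm R^2+\norm{q_1\Psi}^2+\delta,\qquad R=D_1^\ell\Psi-\nabla_1p_1\Psi .
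\end{equation}
The function $R$ replaces $\nabla_1q_1\Psi$, which is not bounded uniformly in $\eps$. An
energy estimate shows that $\cE$ is comparable to the conserved energy corrected by
expectations of one-particle operators of finite rank. We show that these corrections vary at a
rate $O(\cE)$, so Gr\"onwall's lemma applies. The same quantity $\cE$ bounds the error made by
cutting off $\Psi$ near $\partial\Omega$. Duhamel's formula then shows that $\Psi$ is close in
norm to $\Psi_N$. The only property of the true dynamics used in this last step is unitarity.

Our assumptions are the following.
\begin{itemize}
\item[(A1)] The Hamiltonian is $H_N^\eps$, where $\eps=\eps_N\in[0,1/N]$.
\item[(A2)] The scattering length satisfies $\log\fa=4\pi N/b+O(\log N)$ for some $b>0$.
\item[(A3)] The function $\varphi_0\in H^4(\R^2)$ is normalized, and $T<T_*$, where $[0,T_*)$
is the maximal interval of existence of the $H^1$ solution of \eqref{NLS}.
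\end{itemize}
By persistence of regularity \cite{Ca}, $\varphi\in C^j([0,T];H^{4-2j})$ for $j=0,1,2$.

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A3)}. There is a constant $C$ such that, for every normalized
$\Psi_N(0)\in\mathcal H^{(N)}\cap H^1$,
\[
\sup_{0\leq t\leq T}\alpha_N(t)\leq C\Big(\beta(\Psi_N(0))+\frac{\log N}{N}\Big).
\]
\end{theorem}

By \cite[Section 2]{KP} we have $\tr|\gamma_N^{(k)}-p^{\otimes k}|\leq\sqrt{8k\alpha_N}$. This
gives the following.

\begin{corollary}
If $\Psi_N(0)=\varphi_0^{\otimes N}$, then for $k\leq N$ and $t\leq T$,
\[
\tr\big|\gamma_N^{(k)}(t)-p(t)^{\otimes k}\big|\leq C\sqrt{\frac{k\log N}{N}}.
\]
\end{corollary}

\begin{remark}
The initial state need not have any short-range correlations, and its energy per particle need
not converge to that of $\varphi_0$.
\end{remark}

\begin{remark}
By \eqref{ag}, the assumptions include $V(x)=bN^{2\gamma-1}v(N^\gamma x)$ for every
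$\gamma\geq1$. We make no claim about times $t\geq T_*$.
\end{remark}

\subsection{Examples}
For the facts about \eqref{NLS} used here we refer to \cite{Ca}.

\subsubsection{Weak attraction and the Townes soliton}
If $b<b_*$ then $T_*=\infty$ for all $\varphi_0$, and Theorem \ref{thm:main} holds on every
bounded interval. The same is true for $b=b_*$ and the soliton
$\varphi(t)=\ee^{\ii t}Q/\norm Q$.

\subsubsection{A collapsing condensate}
Let $b>b_*$, $\varphi_0=Q/\norm Q$ and $\Psi_N(0)=\varphi_0^{\otimes N}$. The energy of
$\varphi_0$ is negative, so $T_*<\infty$. By the concentration theorem for radial solutions
\cite{MT}, $\liminf_{t\uparrow T_*}\int_{|x|<\tau}|\varphi(t)|^2\geq b_*/b$ for every $\tau>0$.
Hence
\[
\liminf_{t\uparrow T_*}\lim_{N\to\infty}\norm{\one_{|x_1|<\tau}\Psi_N(t)}^2\geq b_*/b .
\]
A fixed fraction of the particles gathers in an arbitrarily small disc.

\subsection{Proof of Theorem \ref{thm:main}}
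By \eqref{limit} the unitary groups converge strongly as $\eps\to0$ at fixed $N$. Since our
constants do not depend on $\eps$, we may assume that $\eps>0$. We choose $r\leq1$ so that
\[
\pi r^2\sup_{t\leq T}\norm{\varphi(t)}_\infty^2\leq\sigma^2 .
\]
Let $\chi$ be a smooth function of $S$ with values in $[0,1]$, equal to $1$ for
$S\leq3\sigma^2$ and to $0$ for $S\geq4\sigma^2$. Multiplication by $\chi$ maps $H^1(\R^{2N})$
into $H^1_0(\Omega)$, and $|\nabla_i\chi|\leq C/N$.

\subsubsection{Counting and the boundary layer}

\begin{lemma}\label{lem:count}
Let $\Theta\in\mathcal H^{(N)}$ with $\norm\Theta\leq1$, and let $A$ be a bounded one-particle
operator. Then
\begin{align}
\Big\|\frac1N\sum_iA_i\Theta\Big\|^2&\leq4\norm A^2\big(\norm{q_1\Theta}^2+1/N\big)
\qquad\text{if }pAp=0,\label{count}\\
\norm{\one_{S\geq3\sigma^2}A_1\Theta}^2&\leq C\norm A^2\big(\norm{q_1\Theta}^2+1/N\big).
\label{layer}
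\end{align}
\end{lemma}

\begin{proof}
If $pAp=0$ then $A=Aq+qAp$. The first part contributes at most $\norm A\norm{q_1\Theta}$ to the
norm. For the second we expand the square. The diagonal terms give $\norm A^2/N$, and
\[
|\av{(qAp)_1\Theta,(qAp)_2\Theta}|=|\av{(qAp)_1q_2\Theta,(qAp)_2q_1\Theta}|
\leq\norm A^2\norm{q_1\Theta}^2 .
\]
This proves \eqref{count}.

Write $S=\int|N^{-1}\sum_j\ee^{\ii k\cdot x_j}|^2\,\dd\mathsf m(k)$ with a Gaussian probability
measure $\mathsf m$. By the choice of $r$ we have
$\int|\av{\varphi,\ee^{\ii k\cdot x}\varphi}|^2\dd\mathsf m\leq\sigma^2$. So on
$\{S>2\sigma^2\}$,
\[
\int\Big|\frac1N\sum_j\ee^{\ii k\cdot x_j}-\av{\varphi,\ee^{\ii k\cdot x}\varphi}\Big|^2
\dd\mathsf m(k)\geq(\sqrt2-1)^2\sigma^2 .
\]
Now \eqref{count} gives $\norm{\one_{S>2\sigma^2}\Theta}^2\leq C(\norm{q_1\Theta}^2+1/N)$.
Moving one particle changes $S$ by at most $2/N$. Hence
$\one_{S\geq3\sigma^2}A_1=\one_{S\geq3\sigma^2}A_1\one_{S>2\sigma^2}$, and \eqref{layer}
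follows.
\end{proof}

\subsubsection{Two-particle terms}
We abbreviate
\[
w=(N-1)U^\ell,\quad W=b|\varphi|^2,\quad h=-\Delta-W,\quad\mu=\av{\varphi,W\varphi},\quad
Z=w_{12}-W_1-W_2+\mu .
\]
To $\psi\in H^2(\R^2)$ we associate
\begin{equation}\label{B}
B=\kb\psi\varphi+\kb\varphi\psi,\qquad\nu=2b\im(\bar\varphi\,B\varphi),\qquad
Y=q\nu p+p\nu q,
\end{equation}
and the two-particle operator
\[
M=-\tfrac\ii2[Z,B_1+B_2]-\tfrac12(Y_1+Y_2).
\]
The operator $Z$ will appear in the energy, and $M$ in the time derivative of $\av{B_1}$.

\begin{lemma}\label{lem:two}
Let $\Phi\in H^1_0(\Omega)$ be symmetric with $\norm\Phi\leq1$, and let
$\norm\psi_{H^2}\leq1$. Then
\begin{align*}
|\av{\Phi,Z\Phi}|&\leq\kappa\sqrt\sigma\,\norm{\nabla_1q_1\Phi}^2+C(\norm{q_1\Phi}^2+\delta),\\
|\av{\Phi,M\Phi}|&\leq C(\beta(\Phi)+\delta).
\end{align*}
\end{lemma}

\begin{proof}
Let $A$ be $Z$ or $M$, and put $\Phi^\perp=(1-p_1p_2)\Phi=q_1\Phi+p_1q_2\Phi$. Since $A$ is
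self-adjoint and symmetric in the two particles,
\[
|\av{\Phi,A\Phi}|\leq5\underbrace{\norm{p_2Ap_1p_2}}_{\rm(I)}
+\underbrace{|\av{\Phi^\perp,A\Phi^\perp}|}_{\rm(II)}
+2\underbrace{|\av{q_1q_2\Phi,Ap_1p_2\Phi}|}_{\rm(III)}.
\]

\step{Term {\rm(I)}.}
The function $w$ is radial with range $\bar\ell=\max(\ell,2\eps)\leq2/N$. So
$|\hat w(k)-\hat w(0)|\leq C\min(1,\bar\ell^2|k|^2)$, and \eqref{U} and Cauchy--Schwarz give
\[
\norm{w*u-bu}_\infty\leq C\delta\norm u_{H^2}.
\]
Therefore $p_2Zp_2=(w*|\varphi|^2-W)_1p_2=O(\delta)$, and also $p_2[Z,B_1]p_2=O(\delta)$. Since
$\int\nu=0$,
\[
-\frac\ii2p_2[Z,B_2]p_2=\frac1{2b}\int Z(x_1,y)\nu(y)\,\dd y\;p_2
=\frac12\big(\nu_1-\av{\varphi,\nu\varphi}\big)p_2+O(\delta).
\]
Multiplied by $p_1$ on the right, the main term becomes $\frac12(q\nu p)_1p_2$. This equals
$\frac12p_2(Y_1+Y_2)p_1p_2$. Hence ${\rm(I)}\leq C\delta$ in both cases.

\step{Term {\rm(II)}.}
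Put $\Theta=q_1\Phi$ and take $\tau=\bar\ell$ in \eqref{zeta}. Then
$|w|\leq\kappa\nabla\cdot\zeta$, so that
\[
\av{\Theta,|w_{12}|\Theta}\leq\kappa\norm{\nabla_1\Theta}\,\norm{\bar\zeta\Theta}.
\]
Separating the region $|x|>r$, where $|\zeta|\leq1/r$, we get
\[
\norm{\bar\zeta\Theta}^2\leq2\Big\langle\Theta,
\frac{\one_{|x_{12}|\leq r}\one_{|x_{13}|\leq r}}{|x_{12}||x_{13}|}\Theta\Big\rangle
+\frac2{N-1}\norm{\zeta_{12}\Theta}^2+C\norm\Theta^2 .
\]
Since $\norm{|\zeta|^2}_{64/63}\leq CN^{1/2}$, Sobolev's inequality bounds the second term by
$CN^{-1/2}\beta(\Phi)$.

For the first term we use Kato's inequality $|x|^{-1}\leq\kappa\sqrt{-\Delta}$, which implies
$|x_{12}|^{-1}|x_{13}|^{-1}\leq\kappa(-\Delta_2-\Delta_3)$. We apply this to
$\theta(|x_{12}|/2r)\theta(|x_{13}|/2r)\Theta$. By \eqref{sparse} the result is at most
\[
\kappa\norm{\one_{|x_{13}|\leq2r}\nabla_2\Theta}^2+C\norm\Theta^2
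\leq\kappa\sigma\norm{\nabla_2\Theta}^2+C\norm\Theta^2 .
\]
Inserting $1=p_2+q_2$ gives $\norm{\nabla_2\Theta}\leq\norm{\nabla_1q_1\Phi}+C\norm{q_1\Phi}$.
Since $\norm{|w_{12}|^{1/2}p_1}\leq C$, we conclude that
\[
\norm{|w_{12}|^{1/2}\Phi^\perp}^2\leq\kappa\sqrt\sigma\,\norm{\nabla_1q_1\Phi}^2
+C\norm{q_1\Phi}^2 .
\]
This is the required bound for $A=Z$. For $A=M$ we use in addition
$\norm{|w_{12}|^{1/2}B_i}\leq C$ and obtain ${\rm(II)}\leq C\beta(\Phi)$.

\step{Term {\rm(III)}.}
The function $A\varphi^{\otimes2}$ is a finite sum of tensor products of $L^2$ functions and of
terms $w(x_1-x_2)u(x_1)u'(x_2)$, with $u,u'$ bounded in $L^2\cap L^\infty$. We have
$\norm w_1\leq C$ and $\norm{|w|}_{H^{-1}}^2\leq C\log N$, and $(1-\Delta)^{-1}$ has a positive
kernel. Hence
\[
\mathsf k=(1-\Delta_1)^{-1/2}q_2A\varphi^{\otimes2}
\]
is the kernel of an operator of norm at most $C$, and
$\norm{\mathsf k}_{L^2(\R^4)}^2\leq C\log N$.

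Let $\Phi_j$ be the partial scalar product of $\Phi$ with $\varphi(x_1)\varphi(x_j)$. As in
\cite[Section 4]{KP} we symmetrize before applying Cauchy--Schwarz:
\[
{\rm(III)}\leq\beta(\Phi)^{1/2}\,\Big\|\frac1{N-1}\sum_{j\geq2}\mathsf k(x_1,x_j)\Phi_j\Big\|.
\]
In the square of the last norm the diagonal terms contribute at most $C\delta$. The scalar
product of two different summands equals
\[
\Big\|\int\overline{\mathsf k(x_1,x_2)}\,\Phi_3\,\dd x_2\Big\|^2\leq C\norm{q_2\Phi_3}^2
\leq C\norm{q_1\Phi}^2 .
\]
Thus ${\rm(III)}\leq C\beta(\Phi)^{1/2}(\norm{q_1\Phi}^2+\delta)^{1/2}$, and Young's inequality
completes the proof.
\end{proof}

\subsubsection{An energy estimate}
Let $B^h=ph+hp-php$. It has the form \eqref{B} with
$\psi=h\varphi-\frac12\av{\varphi,h\varphi}\varphi$. Subtracting $\av{B_1^h}$ from the energy
removes the terms linear in $q$, as happens in the generators of fluctuations in
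\cite{BOS,LNS}.

\begin{lemma}\label{lem:energy}
Let $\Psi$ be controlled, define $R$ and $\cE$ by \eqref{defE}, and put
$\Phi=\Psi/F_{\ell_*}$. Then
\begin{equation}\label{Phi}
\norm{\Psi-\Phi}\leq CN\ell_*,\qquad\beta(\Phi)+\beta(\chi\Phi)\leq C\cE,
\end{equation}
and
\begin{equation}\label{energy}
\big|E^\Psi-\av{B_1^h}-\mu/2-\norm R^2\big|\leq\tfrac12\norm R^2+C(\norm{q_1\Psi}^2+\delta).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{hardy1} with $s=\tau=\ell$ and write $D_1^\ell\Psi=R+\nabla_1p_1\Psi$. The
function $R$ is sparse. Also
$\norm{\omega^{1/2}\one_{\varrho\leq r}\nabla_1p_1\Psi}^2\leq C\ell$, because $\nabla\varphi$
is bounded and $\omega\leq2\ell/|x_{12}|$. Therefore
\begin{equation}\label{three}
\av{\varrho^{-2}\one_{\varrho\leq2\ell}}\leq\kappa\sigma\norm R^2+C\ell .
\end{equation}

Write $F=F_{\ell_*}$. We have $F\geq1$, with equality unless some pair is closer than $\ell_*$.
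By \eqref{pair}, $\norm{\one_{F>1}\Psi}\leq CN\ell_*$, which gives the first bound in
\eqref{Phi}. In the same way $\norm{\one_{F>1}\nabla_1p_1\Psi}\leq CN\ell_*$; for pairs
containing particle $1$ we use that $\nabla\varphi$ is bounded. Now
\[
\nabla_1q_1\Phi=F^{-1}R+F^{-1}(D_1^{\ell_*}-D_1^\ell)\Psi+(F^{-1}-1)\nabla_1p_1\Psi
+\nabla_1p_1(\Psi-\Phi).
\]
With \eqref{ranges} and \eqref{three} this yields
\begin{equation}\label{gradPhi}
\norm{\nabla_1q_1\Phi}^2\leq\kappa\norm R^2+C\delta .
\end{equation}
Hence $\beta(\Phi)\leq C\cE$. The bound on $\beta(\chi\Phi)$ follows from \eqref{layer} and
\[
\nabla_1q_1\chi\Phi=\chi\nabla_1q_1\Phi+(\chi-1)\nabla_1p_1\Phi+\nabla_1p_1(1-\chi)\Phi
+(\nabla_1\chi)\Phi .
\]

For \eqref{energy} we expand
\[
\norm{D_1^\ell\Psi}^2=\norm R^2+2\re\av{D_1^\ell\Psi,\nabla_1p_1\Psi}
-\norm{\nabla_1p_1\Psi}^2 .
\]
Replacing $D_1^\ell$ by $\nabla_1$ in the middle term costs at most
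\[
2N\norm{\one_{|x_{12}|\leq\ell}\Psi}\,\norm{\xi^\ell}\,\norm{\nabla\varphi}_\infty\leq CN\ell .
\]
The last two terms then equal $\av{(B^h+W-qWq)_1}$. We insert this in \eqref{square} with
$s=\ell$, and bound the three-particle term by Lemma \ref{lem:cyc} and \eqref{three}. It
follows that the left-hand side of \eqref{energy} is at most
\[
\tfrac12|\av Z|+\kappa\sigma\norm R^2+C(\norm{q_1\Psi}^2+\delta).
\]
Since $\norm Z\leq C\ell^{-2}$, replacing $\Psi$ by $\Phi$ in $\av Z$ costs
$C\ell^{-2}N\ell_*=C/N$. By Lemma \ref{lem:two} and \eqref{gradPhi}, the total coefficient of
$\norm R^2$ is at most $\kappa\sqrt\sigma\leq1/2$.
\end{proof}

\subsubsection{The evolution of one-particle observables}
Let $\Psi(t)$ solve the Schr\"odinger equation for \eqref{H} on $\Omega$ with Dirichlet
boundary conditions, and let $\Psi(0)$ be controlled. The energy $E^\Psi$ is conserved, so
$\Psi(t)$ is controlled uniformly in $t$. The function $\tP=\chi\Psi$ belongs to
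$C(\R;H^1)\cap C^1(\R;H^{-1})$ on the whole of $\R^{2N}$, and
\begin{equation}\label{source}
\ii\partial_t\tP=H_N^\eps\tP+J,\qquad
J=2\sum_i\nabla_i\chi\cdot\nabla_i\Psi+(\Delta\chi)\Psi .
\end{equation}
The source $J$ is supported in $\{S\geq3\sigma^2\}$.

From the definition of $S$ we get $|\Delta\chi|\leq C$ and
$|\nabla_i\chi-\nabla_j\chi|\leq C|x_{ij}|/N$. The latter bound cancels the singularity of
$\xi^\ell$:
\[
\Big|\sum_{i\neq j}\nabla_i\chi\cdot\xi^\ell_{ij}\Big|
=\Big|\sum_{i<j}(\nabla_i\chi-\nabla_j\chi)\cdot\xi^\ell_{ij}\Big|\leq C .
\]
Hence $|J|\leq C\one_{S\geq3\sigma^2}(|\Psi|+N^{-1}\sum_i|D_i^\ell\Psi|)$. Using
$D_1^\ell\Psi=R+\nabla_1p_1\Psi$ and \eqref{layer}, we obtain
\begin{equation}\label{J}
\norm J^2\leq C\cE\leq C .
\end{equation}

\begin{lemma}\label{lem:evol}
Let $\psi$ have norm at most one in $C([0,T];H^2)\cap C^1([0,T];L^2)$. Define $B$ and $Y$ by
\eqref{B}, and put $B'=\dot B+\ii[h,B]+Y$. Then for $t\leq T$,
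\[
\Big|\av{\tP,B_1\tP}\Big|_0^t-\int_0^t\av{\tP,B_1'\tP}\Big|\leq\frac CN+C\int_0^t\cE .
\]
\end{lemma}

\begin{proof}
By \eqref{source} and symmetry,
\[
\frac{\dd}{\dd t}\av{\tP,B_1\tP}=\av{\tP,(\dot B-\ii[\Delta,B])_1\tP}
+2(N-1)\im\av{\tP,V_{12}B_1\tP}+2\im\av{B_1\tP,J}.
\]
The last term is $O(\cE)$, by \eqref{J}, the support of $J$, and \eqref{layer}. We claim that
\begin{equation}\label{replace}
\Big|\int_0^t\av{\tP,((N-1)V-w)_{12}B_1\tP}\Big|\leq\frac CN .
\end{equation}

Assume this for the moment. After replacing $(N-1)V$ by $w$, the first two terms become
\[
\av{\tP,((\dot B+\ii[h,B])_1-\ii[Z,B_1])\tP}=\av{\tP,B_1'\tP}+\av{\tP,M\tP}.
\]
Since $\norm M\leq C\ell^{-2}$, we may replace $\tP$ by $\chi\Phi$ in the last term at a cost
$C/N$. By Lemma \ref{lem:two} and \eqref{Phi} this term is $O(\cE)$, and the lemma follows.

It remains to prove \eqref{replace}. We test the equation against $f_\ell-1$ times a smooth
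function. This is a version of the correction used by Pickl \cite{P2} in the Gross--Pitaevskii
scaling.

\step{Smoothing the test function.}
Put $U=U^\ell f_\ell$. By \eqref{U} and \eqref{pair}, we may replace $w$ by $(N-1)U$ in
\eqref{replace} at a cost $C/N$. Cauchy--Schwarz, \eqref{pair} and \eqref{charge} give
\begin{equation}\label{leg}
|\av{\tP,(V-U)_{12}\,u\otimes\Xi}|\leq C\norm u_\infty\norm\Xi
\end{equation}
for functions $u$ of $x_1$ and $\Xi$ of $x_2,\dots,x_N$.

Now $B_1\tP$ is a sum of two such products with $\norm u_{H^2}\leq C$. We have
$\norm{(1-P)u}_\infty\leq C\lambda$. Moreover $\norm{(1-P)\Xi}\leq C\lambda\sqrt N$, because by
\eqref{Phi} the function $\tP$ is within $CN\ell_*$ of $\chi\Phi$, whose $H^1$ norm is at most
$C\sqrt N$. By \eqref{leg} and symmetry, we may therefore replace $B_1\tP$ in \eqref{replace}
by
\[
\Theta=\tfrac12P(B_1+B_2)\tP,
\]
at a cost $CN^{3/2}\lambda\leq C/N$.

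By \eqref{charge} and Sobolev's inequality in the variable $x_{ij}$ we have
$\norm{V_{ij}\tP}_{H^{-2}}\leq C$. Thus $\norm{\partial_t\tP}_{H^{-2}}\leq CN^2$. Since $B_i$
is bounded on $H^{\pm2}$,
\begin{equation}\label{Theta}
\norm\Theta_{H^4}\leq C\lambda^{-4},\qquad\norm{\partial_t\Theta}_{H^2}\leq CN^2\lambda^{-4}.
\end{equation}

\step{Using the equation.}
Put $e=f_\ell-1$. By \eqref{fs}, $\norm e+\norm{|x|\nabla e}\leq C\ell$. By \eqref{div},
$(-2\Delta-V)e=V-U$. Hence
\[
(V-U)_{12}\Theta=H_N^\eps(e_{12}\Theta)+2(\nabla e)_{12}\cdot(\nabla_1-\nabla_2)\Theta
+e_{12}\Delta\Theta+\sum_{\substack{i<j\\(i,j)\neq(1,2)}}V_{ij}e_{12}\Theta .
\]
We take the scalar product with $\tP$. Sobolev's inequality will be applied in at most four
real variables at a time, so its constants do not depend on $N$.

As an $L^2$-valued function of $x_{12}$, $\Theta$ is even, with $C^2$ norm at most
$C\norm\Theta_{H^4}$. Its gradient is thus bounded by $C|x_{12}|\norm\Theta_{H^4}$. So the
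second and third terms on the right have $L^2$ norm at most $C\ell\norm\Theta_{H^4}$.

In the sum, $x_{ij}$ and $x_{12}$ are independent variables, and \eqref{charge} gives
\[
|\av{\tP,V_{ij}e_{12}\Theta}|\leq\norm{V_{ij}^{1/2}\Psi}\cdot C\sqrt g\,\ell\norm\Theta_{H^4}
\leq C\ell\norm\Theta_{H^4}.
\]

The first term contributes $\av{\ii\partial_t\tP-J,e_{12}\Theta}$. We integrate by parts in
time and use $\norm{e_{12}\Theta'}\leq C\ell\norm{\Theta'}_{H^2}$ for $\Theta'=\Theta$ and
$\Theta'=\partial_t\Theta$. Altogether, \eqref{Theta} yields
\[
(N-1)\Big|\int_0^t\av{\tP,(V-U)_{12}\Theta}\Big|\leq CN^3\ell\lambda^{-4}=\frac CN .\qedhere
\]
\end{proof}

\subsubsection{A bound on $\cE$}
We apply Lemma \ref{lem:evol} to constant multiples of $p$ and $B^h$. The derivation
$A\mapsto\dot A+\ii[h,A]$ sends $p$ to $0$ and $h$ to $-\dot W$. For $B=p$ we have $\nu=0$, so
$B'=0$. For $B=B^h$ we have $B\varphi=\ii\dot\varphi$ and $\nu=\dot W$, so
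\[
B'=-(p\dot W+\dot Wp-p\dot Wp)+q\dot Wp+p\dot Wq=-p\dot Wp=-\tfrac12\dot\mu\,p .
\]
Put $\tilde\alpha=1-\av{\tP,p_1\tP}$ and
\[
\mathcal G=E^\Psi-\av{\tP,B^h_1\tP}-\mu/2+K(\tilde\alpha+\delta).
\]

Since $\tilde\alpha=\av{1-\chi^2}+\norm{q_1\tP}^2$, we get from \eqref{layer}
\[
\tfrac12\norm{q_1\Psi}^2\leq\tilde\alpha\leq C(\norm{q_1\Psi}^2+1/N).
\]
Applying \eqref{layer} to both factors of each scalar product, we also get
\[
|\av{B_1^h}-\av{\tP,B^h_1\tP}|
\leq|\av{(1-\chi)\Psi,B^h_1\Psi}|+|\av{B^h_1\tP,(1-\chi)\Psi}|
\leq C(\norm{q_1\Psi}^2+1/N).
\]
By \eqref{energy} we can therefore fix $K$ so large that $\cE/C\leq\mathcal G\leq C\cE$.
Lemma \ref{lem:evol} and conservation of $E^\Psi$ give
\[
\mathcal G(t)-\mathcal G(0)\leq-\frac12\int_0^t\dot\mu\,\tilde\alpha+\frac CN+C\int_0^t\cE .
\]
Gr\"onwall's lemma now yields
\begin{equation}\label{gronwall}
\cE(t)\leq C\cE(0)\qquad(0\leq t\leq T).
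\end{equation}

\subsubsection{The initial state and removal of the boundary}
Let $d=\beta(\Psi_N(0))+\delta$. We may assume that $d$ is smaller than a fixed constant, since
otherwise there is nothing to prove.

\begin{lemma}\label{lem:init}
We have $\norm{\one_\Omega(F_\ell-1)P}\leq CN^{-6}$. Let $\Psi(0)$ be the normalization of
$\chi F_\ell P\Psi_N(0)$. Then $\Psi(0)$ is controlled, and
$\norm{\Psi(0)-\Psi_N(0)}^2+\cE(0)\leq Cd$.
\end{lemma}

\begin{proof}
Since $|P\Theta|^2\leq P|\Theta|^2$, the square of the operator norm is at most
$\sup\mathbb E[\one_\Omega(F_\ell-1)^2]$. Here $x_1,\dots,x_N$ are independent Gaussian vectors
with densities at most $\lambda^{-2}$, and the supremum is over their means.

Suppose that no disc of radius $2r$ contains more than $n=\kappa\sigma N$ of the points
$x_1,\dots,x_{i-1}$. Then at most $n$ of the factors $f_\ell(x_{ij})$ with $j<i$ differ from
$1$. By \eqref{fs} we have $f_\ell^{4n}\leq\ell/|x|$ for $|x|\leq\ell$, as $\sigma$ is small.
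Hence
\[
\prod_{j<i}f_\ell(x_{ij})^4\leq1+\sum_{j<i}\frac{\ell}{|x_{ij}|}\one_{|x_{ij}|\leq\ell}.
\]
Integrating out $x_N,x_{N-1},\dots$ in turn gives
$\mathbb E[\one_\Omega F_\ell^4]\leq(1+CN\ell^2\lambda^{-2})^N\leq2$. The event $F_\ell>1$ has
probability at most $CN^2\ell^2\lambda^{-2}=CN^{-24}$. The first claim follows by
Cauchy--Schwarz.

Write $\Theta=\Psi_N(0)$. Both $\Theta$ and $\nabla_1p_1\Theta$ have $H^1$ norm at most
$C\sqrt N$, so $P$ changes them by at most $C\lambda\sqrt N$. By the first claim and
\eqref{layer} we find, with errors measured in $L^2$,
\begin{align*}
\chi F_\ell P\Theta&=\Theta+O(\sqrt d),\\
D_1^\ell(\chi F_\ell P\Theta)&=F_\ell\nabla_1(\chi P\Theta)=\chi P\nabla_1\Theta+O(1/N)
=\nabla_1p_1\Theta+O(\sqrt d).
\end{align*}
The remaining claims follow from this and Lemma \ref{lem:apriori}.
\end{proof}

\step{Conclusion of the proof.}
Start the Dirichlet evolution from the state of Lemma \ref{lem:init}. By \eqref{gronwall},
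$\cE(t)\leq Cd$ on $[0,T]$. Duhamel's formula for \eqref{source}, together with \eqref{J} and
\eqref{layer}, gives
\[
\norm{\Psi_N(t)-\tP(t)}\leq\norm{\Psi_N(0)-\tP(0)}+\int_0^t\norm J\leq C\sqrt d .
\]
Using \eqref{layer} and \eqref{Phi} once more, we obtain on $[0,T]$
\begin{equation}\label{final}
\cE+\norm{\Psi_N-\tP}^2+\norm{\Psi_N-\Phi}^2+\beta(\Phi)\leq Cd .
\end{equation}
In particular $\alpha_N=\norm{q_1\Psi_N}^2\leq Cd$. This proves Theorem \ref{thm:main}.\qed

\section{Convergence in norm}\label{sec:norm}

\subsection{Outline and main result}
We now identify the state of the particles outside the condensate. The usual approach compares
the generator of their dynamics with a Bogoliubov Hamiltonian. For point interactions that
Hamiltonian needs a divergent renormalization. The linearization of \eqref{NLS} does not, and
we work with it instead. It defines a family of annihilation operators. Lemma \ref{lem:evol}
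will show that each of them nearly annihilates $\Psi_N(t)$. This determines $\Psi_N(t)$ up to a
phase, once we know that no excitations escape to infinity.

Let $\mathcal F_t$ be the bosonic Fock space over $\varphi(t)^\perp$, with number operator
$\cN$. Every $\Theta\in\mathcal H^{(N)}$ has a unique expansion
\[
\Theta=\sum_{k=0}^N\frac{a^*(\varphi(t))^{N-k}}{\sqrt{(N-k)!}}\,\Theta_k,\qquad
(\Theta_k)_k\in\mathcal F_t .
\]
As shown in \cite{LNSS}, the map $\mathcal I_t\Theta=(\Theta_k)_k$ is an isometry onto
$\{\cN\leq N\}$. For $u\perp\varphi(t)$ it transforms
\begin{equation}\label{rule}
\frac1{\sqrt N}\sum_i(\kb\varphi u)_i\qquad\text{into}\qquad\sqrt{1-\cN/N}\;a(u).
\end{equation}

The linearized equation for $u(t)\perp\varphi(t)$ is
\begin{equation}\label{lin}
\ii\partial_tu=hu-2b\,q\big(\re(\bar\varphi u)\,\varphi\big).
\end{equation}
Its flow is a real-linear bijection from $\varphi_0^\perp$ to $\varphi(t)^\perp$ that preserves
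$\im\av{u,u'}$. The flow and its inverse are bounded on $L^2$ and on $H^2$, because the
generator differs from $-\Delta$ by a map that is bounded on both spaces. We write the flow as
$\mathsf U+\mathsf V$, with $\mathsf U$ linear and $\mathsf V$ antilinear. Its inverse is then
$\mathsf U^*-\mathsf V^*$. Consequently $\mathsf U^*\mathsf U\geq1$ and
$\mathsf U\mathsf U^*\geq1$, and $\mathsf U^*$ is bounded on $H^2$.

We show in Lemma \ref{lem:HS} that $\mathsf V$ is Hilbert--Schmidt. By Shale's theorem
\cite{Sh}, there is then a unitary map $\mathbb U:\mathcal F_0\to\mathcal F_t$ with
\[
\mathbb U\,a(u)\,\mathbb U^*=a_t(u):=a(\mathsf Uu)-a^*(\mathsf Vu).
\]
The Bogoliubov state $\Upsilon(t)$ is the image of the vacuum under $\mathbb U$. It does not
depend on $N$, $\eps$ or $v$.

\begin{theorem}\label{thm:norm}
Assume {\rm(A1)--(A3)}. Let $\varphi_0$ be a Schwartz function and
$\Psi_N(0)=\varphi_0^{\otimes N}$. Then for every $t\in[0,T_*)$,
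\[
\lim_{N\to\infty}\,\inf_{\omega\in\R}\,
\norm{\mathcal I_t\Psi_N(t)-\ee^{\ii\omega}\Upsilon(t)}=0 .
\]
\end{theorem}

\begin{remark}
By lower semicontinuity, $\liminf_NN\alpha_N(t)\geq\norm{\mathsf V}_{\rm HS}^2$. This is
positive for small $t>0$, since $\mathsf Vu=\ii tb\,q(\varphi_0^2\bar u)+o(t)$ for $u\in H^2$.
The rate in Theorem \ref{thm:main} is therefore optimal up to the logarithm.
\end{remark}

\subsection{Proof of Theorem \ref{thm:norm}}
Fix $t$. If $\eps_N=0$, then by \eqref{limit} we can replace it by a positive number while
changing $\Psi_N(t)$ by at most $1/N$. So we assume $\eps>0$. Let $\Psi$ and $\Phi$ be as in
\eqref{final}, where now $d=\delta$.

\subsubsection{The linearized flow}

\begin{lemma}\label{lem:HS}
The operator $\mathsf V$ is Hilbert--Schmidt.
\end{lemma}

\begin{proof}
Consider \eqref{lin} on all of $L^2$ and pass to the interaction picture with respect to
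$-\Delta$. The linear and antilinear parts of the flow then satisfy
\[
\dot{\mathsf U}=\mathsf A\mathsf U+\dot{\mathsf Y}\mathsf V,\qquad
\dot{\mathsf V}=\mathsf A\mathsf V+\dot{\mathsf Y}\mathsf U,
\]
with $\mathsf A$ and $\dot{\mathsf Y}$ bounded and $\mathsf Y(0)=0$. Up to an integral of
rank-one operators, the Fourier kernel of $\mathsf Y(t)$ is a constant times
\[
\int_0^t\ee^{\ii s(|k|^2+|k'|^2)}\,\widehat{\varphi(s)^2}(k+k')\,\dd s .
\]
Integration by parts bounds this by $(1+|k|^2+|k'|^2)^{-1}m(k+k')$ with $m\in L^2(\R^2)$. So
$\mathsf Y$ is bounded in the Hilbert--Schmidt norm. The operator
$\mathsf X=\mathsf V-\mathsf Y\mathsf U$ vanishes at time $0$ and satisfies
$\dot{\mathsf X}=\mathsf A\mathsf X+\mathsf A\mathsf Y\mathsf U-\mathsf Y\dot{\mathsf U}$. By
Duhamel's formula it is Hilbert--Schmidt as well.
\end{proof}

\subsubsection{A bound for a single mode}
Let $\cL=\sum_i(q(1-\Delta)q)_i+\log N$, with $q=q(t)$. For normalized $\Theta$ we have
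$\av{\Theta,\cL\Theta}=N(\beta(\Theta)+\delta)$. We use the same letter for the corresponding
operator on $\mathcal F_t$. It commutes with $\cN$ and satisfies $\cL\geq\cN+1$. We write
$\Phi=\Phi(t)$ and identify it with $\mathcal I_t\Phi$. By \eqref{final},
\begin{equation}\label{LPhi}
\norm{\Psi_N(t)-\Phi}^2\leq C\delta,\qquad\av{\Phi,\cL\Phi}\leq C\log N .
\end{equation}
Put $n=N^{1/5}$ and $\Upsilon_N=\theta(\cN/n)\Phi$. Then
$\norm{\mathcal I_t\Psi_N(t)-\Upsilon_N}\to0$.

\begin{lemma}\label{lem:mode}
For $u\in H^2$ with $u\perp\varphi_0$ we have
$\norm{a_t(u)\Upsilon_N}^2\leq CN^{-1/3}\norm u_{H^2}^2$.
\end{lemma}

\begin{proof}
Assume $\norm u_{H^2}=1$, and let $u(\cdot)$ solve \eqref{lin} with initial value $u$. Take
$\psi=\ii u(\cdot)$ in \eqref{B}. Then $pBp=0$ and $\nu=2b\re(\bar\varphi u)$, and \eqref{lin}
gives $B'=0$. Put
\[
\mathsf B_u=\frac1{\sqrt N}\sum_iB_i,\qquad
\mathsf D=\mathsf B_u(t)-\ee^{-\ii tH_N^\eps}\mathsf B_u(0)\ee^{\ii tH_N^\eps}.
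\]

Consider for a moment an arbitrary initial state in Theorem \ref{thm:main}. By Lemma
\ref{lem:evol} and \eqref{final}, $\av{\tP,B_1\tP}$ changes by at most $Cd$ between the times
$0$ and $t$. In this expectation we may replace $B_1$ by $N^{-1}\sum_iB_i$. By \eqref{count}
and \eqref{final}, replacing $\tP$ by the true solution then costs at most
$C\sqrt d\cdot\sqrt d$. So the expectation of $B_1$ in the true solution changes by at most
$Cd$. If $d$ is not small this bound is trivial.

Complex conjugation reverses time in all three evolution equations. Hence this bound and
Theorem \ref{thm:main} also hold when the state is prescribed at time $t$. The former says that
$\pm\mathsf D\leq CN^{-1/2}\cL$. The latter, combined with \eqref{count}, bounds
$\mathsf D\cL^{-1/2}$. Taking adjoints, we have
\[
\norm{\cL^{-1/2}\mathsf D\cL^{-1/2}}\leq CN^{-1/2},\qquad
\norm{\cL^{-1/2}\mathsf D}+\norm{\cL^{-1/2}\mathsf B_u(t)}\leq C .
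\]
With \eqref{LPhi} we obtain $\norm{\cL^{-1/2}\mathsf D\Psi_N(t)}\leq C\sqrt\delta$, and then
\[
\big\|\cL^{-1/2}\big(\mathsf B_u(t)\Phi
-\ee^{-\ii tH_N^\eps}\mathsf B_u(0)\varphi_0^{\otimes N}\big)\big\|\leq C\sqrt\delta .
\]

Now form $\frac12(\ii\mathsf B_u-\mathsf B_{\ii u})$. At time $0$ its one-particle operator is
$\kb{\varphi_0}{u}$, so it annihilates $\varphi_0^{\otimes N}$. At time $t$ its one-particle
operator is $\kb{\varphi}{\mathsf Uu}-\kb{\mathsf Vu}{\varphi}$. By \eqref{rule} it becomes
$a_t(u)$, apart from the square roots. Removing these costs at most
$C\norm{\cN\Phi}/N\leq C\sqrt\delta$. Therefore
\[
\norm{\cL^{-1/2}a_t(u)\Phi}\leq C\sqrt\delta .
\]
The elementary bounds on creation and annihilation operators give
\[
\norm{\cL^{1/2}\one_{\cN\leq n}a_t(u)\Phi}\leq C\sqrt{n\log N},\qquad
\norm{[a_t(u),\theta(\cN/n)]\Phi}\leq Cn^{-1}\sqrt{\log N}.
\]
By Cauchy--Schwarz, $\norm{a_t(u)\Upsilon_N}^2\leq C(\sqrt{n/N}+n^{-2})\log N\leq CN^{-1/3}$.
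\end{proof}

\subsubsection{Summing over the modes}
Let $\Gamma$ be the one-particle density matrix of $\Upsilon_N$, defined by
$\av{u,\Gamma u}=\norm{a(u)\Upsilon_N}^2$. Put $L=N^{1/50}$. Let $E$ be the span of the
eigenfunctions of $-\Delta+|x|^2$ with eigenvalue at most $L^3$, and let $\Pi$ be the projector
onto $E_0=E\cap\varphi(t)^\perp$. We have $\dim E\leq CL^6$, and
$\norm u_{H^2}\leq CL^3\norm u$ on $E$.

\begin{lemma}\label{lem:tight}
As $N\to\infty$ we have $\Pi\to q(t)$ strongly and $\tr(1-\Pi)\Gamma\to0$.
\end{lemma}

\begin{proof}
Let $\vartheta(x)=1-\theta(|x|/2L)$. Since $\xi^\ell$ is real, the Dirichlet solution satisfies
\[
\frac{\dd}{\dd t}\norm{\vartheta_1\Psi}^2
=4\im\av{\vartheta_1\Psi,(\nabla\vartheta)_1\cdot D_1^\ell\Psi}.
\]
Therefore
\[
\norm{\vartheta_1\Psi(t)}\leq\norm{\vartheta_1\Psi(0)}
+\frac CL\sup_{[0,t]}\big(\norm R+\norm{\one_{|x|\geq L}\nabla\varphi}\big).
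\]
The solution $\varphi$ is bounded in the Schwartz space on $[0,t]$, and
$\norm R^2\leq C\delta$. By Lemma \ref{lem:init},
$\norm{\vartheta_1\Psi(0)}\leq C\norm{\vartheta P\varphi_0}+CN^{-6}$. So the right-hand side is
$o(N^{-1/2})$. As $|\Phi|\leq|\Psi|$, it follows that
\[
\tr\vartheta^2\Gamma\leq N\norm{\vartheta_1q_1\Phi}^2\to0 .
\]

The projection of $\varphi(t)$ onto $E$ converges to $\varphi(t)$. For $u\in H^1$ with
$u\perp\varphi(t)$ we therefore have
\[
\dist(u,E_0)\leq C\dist(u,E)\leq C\norm{\vartheta u}+CL^{-1/2}\norm u_{H^1}.
\]
In the last step we used that $(1-\vartheta)u$ has oscillator energy at most
$CL^2\norm u_{H^1}^2$. This proves the strong convergence. Since
$\tr(1-\Delta)\Gamma\leq C\log N$, summing over the eigenfunctions of $\Gamma$ proves the
second claim.
\end{proof}

\step{Conclusion of the proof.}
Choose an orthonormal basis $(u_m)$ of $\varphi_0^\perp$ whose first $m_0=\dim E_0$ elements
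span $\mathsf U^*E_0$. The operator
\[
\widetilde\cN=\mathbb U\,\cN\,\mathbb U^*=\sum_ma_t(u_m)^*a_t(u_m)
\]
is at least $1$ on $\Upsilon(t)^\perp$. Since $\norm{\Upsilon_N}\to1$, it suffices to show that
$y_N:=\av{\Upsilon_N,\widetilde\cN\Upsilon_N}\to0$. As $\mathsf V$ is Hilbert--Schmidt, the
forms $\cN+1$ and $\widetilde\cN+1$ are comparable. In particular $y_N$ is finite.

For $m\leq m_0$ we have $\norm{u_m}_{H^2}\leq CL^3$, because $\mathsf U\mathsf U^*\geq1$ and
$\mathsf U^*$ is bounded on $H^2$. By Lemma \ref{lem:mode}, these modes contribute at most
$CL^{12}N^{-1/3}$ to $y_N$, which tends to zero.

For $m>m_0$ we have $\mathsf Uu_m\perp E_0$. Thus, by Lemma \ref{lem:tight},
\[
\sum_{m>m_0}\norm{a(\mathsf Uu_m)\Upsilon_N}^2\leq\norm{\mathsf U}^2\tr(1-\Pi)\Gamma\to0 .
\]
Finally, $\mathsf U^*$ is invertible, so the spaces $\mathsf U^*E_0$ increase to a dense
subspace of $\varphi_0^\perp$. By Lemma \ref{lem:HS}, $\sum_{m>m_0}\norm{\mathsf Vu_m}^2\to0$.
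Hence
\[
\sum_{m>m_0}\norm{a^*(\mathsf Vu_m)\Upsilon_N}^2
\leq o(1)\,\av{\Upsilon_N,(\cN+1)\Upsilon_N}\leq o(1)(y_N+1).
\]
Altogether $y_N\leq o(1)(y_N+1)$, so $y_N\to0$. This proves Theorem \ref{thm:norm}.\qed

\end{document}
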